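\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Existence of Infinite Trajectories in a High Dimensional Lorentz Mirror Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Infinite trajectories are shown to exist in the Lorentz mirror model on $\Z^d$, with an independent uniformly distributed mirror at every site, when $d$ is large. The dynamics are deterministic and no kinetic limit is taken. The trajectory through a given edge is infinite with probability $1-O(d^{-2})$, and its displacement obeys a lower bound whose exponent approaches the diffusive one as $d$ grows. The proof bounds the law of the particle's history from below by an idealized law on every time scale. Returns of the particle along its own track are controlled by switching a single mirror.
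\end{abstract}

\maketitle

\section{Introduction}

A basic aim of kinetic theory is to show that a deterministic particle in a disordered medium behaves on large scales like a random one. For the Lorentz gas this was achieved in the Boltzmann--Grad limit by Gallavotti \cite{gal}, Spohn \cite{spohn} and Boldrighini, Bunimovich and Sinai \cite{bbs}. Lutsko and T\'oth \cite{lt} later reached times that are polynomially long in the inverse radius of the scatterers. In these results the time horizon is tied to a small parameter. If the medium is fixed and time tends to infinity, the particle keeps meeting its own past and very little is known, see \cite[Section 5.6.3]{dl}. This paper treats infinite times for the standard lattice version of the Lorentz gas.

The starting point is the method by which Matthies, Stone and Theil \cite{mst} derived the linear Boltzmann equation from a Rayleigh gas. They bound the law of the true collision history from below by an idealized law on a set of good histories. As both laws have mass one, the dynamics on the remaining histories need not be analysed. In \cite{mst} the good histories carry all the mass in the limit. Here they do not, and the comparison is applied on every time scale of one fixed system.

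\subsection{The Mirror Model}

The model goes back to Ruijgrok and Cohen \cite{rc}. Each site of $\Z^d$ carries a random mirror with probability $p$, and a particle moves along the edges and is deflected by the mirrors. Every trajectory either closes up or escapes to infinity. It is a long-standing conjecture that all trajectories are finite if $d=2$, while infinite ones occur if $d\geq3$, at least for small $p$, see \cite[Section 13.3]{grim} and \cite{egh}. For the fully occupied lattice, $p=1$, Chiffaudel and Lefevere \cite{cl} give numerical evidence of normal transport in three dimensions.

For planar diagonal mirrors at full density, finiteness follows from bond percolation \cite{bt,grim}. Kozma and Sidoravicius \cite{ks} showed that a planar trajectory reaches distance $n$ with probability at least $1/(2n+1)$. Infinite paths are known to exist if sufficiently many sites redirect the particle at random on each visit \cite{gmv}. The closest result for the deterministic model is due to Elboim, Gloria and Hern\'andez \cite{egh}. For $d\geq4$ and small $p$ they prove that the trajectory is diffusive, and unlikely to close, for times exceeding any given power of $1/p$. For each fixed $p$ their time horizon is finite. Their work builds on the proof by Elboim and Sly \cite{es} that the interchange process has infinite cycles for $d\geq5$.

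We prove that infinite trajectories exist for $p=1$ and all large $d$. To our knowledge this was not known for any $p>0$ in any dimension.

\subsection{Memory and Retracing}

A particle that visits only new sites performs a random walk, and a random walk in high dimensions is unlikely to make a long jump back into its past. This is not enough. Suppose a tiny fraction of the sites sent the particle back the way it came. Nothing would be noticed for a long time, but every trajectory would be finite. A proof must therefore also exclude that the particle creeps back along its track in many small steps, guided by mirrors it has already seen.

Two features of our argument deal with this.
\begin{enumerate}
\item No escape from a heavily explored region is ever constructed. Slow returns are discarded because they use up too much time.
\item A fast return touches the old track many times. Switching the mirror at one of these contacts gives an equally likely trajectory that turns back on itself on many scales at once. Such turning points are rare on every path, for a purely combinatorial reason.
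\end{enumerate}

\section{Model and Main Result}

A \emph{mirror} at $x\in\Z^d$ is a partition of the $2d$ edges at $x$ into $d$ pairs. Let $\omega=(\omega_x)_{x\in\Z^d}$ be independent, uniformly distributed mirrors. Let $X_0=0$, and let $X_1$ be a uniformly chosen neighbour of $0$, independent of $\omega$. The trajectory $X=(X_t)_{t\in\Z}$ is determined by the rule that the edges $\{X_{t-1},X_t\}$ and $\{X_t,X_{t+1}\}$ form a pair of $\omega_{X_t}$ for every $t$.

\begin{prop}\label{prop-basic}
Either $X$ never repeats an edge, or it runs periodically through a finite cycle of distinct edges. The law of $X$ is invariant under the shifts $(X_{u+t}-X_u)_t$, under the reversal $(X_{-t})_t$, and under permutations and sign changes of the coordinates.
\end{prop}

This is proved in section \ref{sec:aux}. In the first case the trajectory is called \emph{infinite}. It then visits each site at most $d$ times, so $|X_t|\to\infty$, where $|\cdot|$ is the $\ell^1$ norm.

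\begin{thm}\label{thm-main}
There are absolute constants $d_0$ and $C$ such that for all $d\geq d_0$,
\[ \P\big(X_s\neq X_t\text{ whenever } s\leq0\leq t\text{ and } s<t\big)\geq1-Cd^{-2}. \]
In particular $X$ is infinite with probability at least $1-Cd^{-2}$, and almost every $\omega$ has infinite trajectories.
\end{thm}

\begin{thm}\label{thm-disp}
For every $\eta>0$ there is a $d(\eta)$ such that for all $d\geq d(\eta)$,
\[ \limsup_{n\to\infty}\P\big(|X_n|\leq n^{1/2-\eta}\big)\leq\eta. \]
\end{thm}

\subsection{Remarks}
\begin{enumerate}
\item The order $d^{-2}$ in the displayed bound of theorem \ref{thm-main} is sharp, since $\P(X_4=0)=(2d-2)/(2d-1)^3$.
\item By Birkhoff's theorem, with probability $1-O(d^{-2})$ at least half of all times separate the past from the future. The number of visited sites then grows linearly.
\item The constant $d_0$ is very large. The proof uses that all mirrors are equally likely, so the conjecture remains open for $p<1$ and in low dimensions. We prove no upper bound on the displacement and no central limit theorem.
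\end{enumerate}

\subsection{Method of Proof}

Let $q_T$ be the probability that time $0$ lies in a loop of length at most $T$. We bound $q_T$ by induction over $T=2^k$.

In section \ref{sec:ideal} the comparison argument of \cite{mst} shows that, while $q_T$ is small, consecutive parts of the history are nearly independent. It follows that a loop is very unlikely to close around many cut times at once. Cut times are a familiar source of independence, see for example \cite{bsz}. The Fourier estimate uses the sumset method of Hal\'asz \cite{hal}.

In section \ref{sec:emp} we show that cut times are also unlikely to be destroyed a few at a time. The open times used there play the part of the relaxed times of \cite{es,egh}, and the switch is the usual splitting move of loop models. The main new step is the combination of this move with the hinges of definition \ref{def-hinge}.

In section \ref{sec:conv} the induction is closed. The initial scale and some elementary facts are treated in section \ref{sec:aux}.

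\subsection{History Set Up}

Intervals of times consist of integers. The letter $C$ denotes absolute constants, which may change from line to line.

\begin{deff}
A \emph{history} is a nearest neighbour path $\gamma$ indexed by an interval. It is a \emph{trail} if it repeats no edge. A \emph{loop} is an interval $[s,t]$ with $s<t$ and $\gamma_s=\gamma_t$, and its length is $t-s$. A time $c\in[a,b]$ is a \emph{cut of $[a,b]$} if no loop contained in $[a,b]$ contains $c$.

A time is an \emph{$n$-cut} of $X$ if no loop of length at most $n$ contains it. We write
\[ q_n:=\P(0\text{ is not an $n$-cut}). \]
\end{deff}

Loops and cuts refer to $X$ unless another history is named. A cut of an interval is a cut of every subinterval containing it. We also use two further facts.
\begin{itemize}
\item[(F1)] Let $a\leq b\leq c\leq c'\leq u$. If $c$ is a cut of $[a,u]$ and $c'$ is a cut of $[b,u]$, then $c'$ is a cut of $[a,u]$. Indeed a loop that starts before $b$ and contains $c'$ also contains $c$.
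\item[(F2)] If $[0,t-1]$ has a cut, then $X_{[0,t]}$ is a trail. Otherwise $X$ has period at most $t-1$, and $[0,t-1]$ is covered by loops inside it.
\end{itemize}

We call $\omega$ \emph{compatible} with a history $\gamma$ on $[0,n]$ if for all $0<i<n$ the edges before and after $\gamma_i$ form a pair of $\omega_{\gamma_i}$. For $\gamma_0=0$ and $n\geq1$,
\begin{equation}\label{eq-weight}
\P(X_{[0,n]}=\gamma)=\frac1{2d}\,\P(\omega\text{ is compatible with }\gamma).
\end{equation}

\section{The Idealized Distribution}\label{sec:ideal}

The result of this section says that loops enclosing many cuts are rare. The length $n$ of the loop is not restricted.

\begin{thm}\label{thm-return}
There are absolute constants $\theta\in(0,10^{-6}]$ and $H_0$ with the following property. Suppose that $q_T\leq\theta$ and $d\geq1/\theta$. Let $I\subset[1,n-1]$ be an interval of $H$ times, where $H_0\leq H\leq T$. Then
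\[ \P\big(X_n=0\text{ and at least $H/2$ times in $I$ are cuts of }[0,n-1]\big)\leq H^{-10}. \]
\end{thm}

Fix times $0=\sigma_0<\sigma_1<\dots<\sigma_J<\sigma_{J+1}=n$. The \emph{idealized history} $\tilde X$ is the concatenation of independent copies of $X_{[0,\sigma_{j+1}-\sigma_j]}$, $0\leq j\leq J$. Thus the medium and the direction are resampled at each $\sigma_j$. Put $\kappa:=2d/(2d-1)$.

\begin{lem}\label{lem-compare}
Let $\gamma$ be a history on $[0,n]$ with $\gamma_0=0$, for which $\sigma_1,\dots,\sigma_J$ are cuts of $[0,n-1]$. Then
\[ \P(X_{[0,n]}=\gamma)\leq\kappa^J\,\P(\tilde X=\gamma). \]
Equality holds if they are cuts of $[0,n]$.
\end{lem}
\begin{proof}
The sets $\{\gamma_i:\sigma_j<i<\sigma_{j+1}\}$, $0\leq j\leq J$, and the singletons $\{\gamma_{\sigma_j}\}$, $1\leq j\leq J$, are pairwise disjoint. So the compatibility conditions on them are independent. The condition at $\gamma_{\sigma_j}$ has probability $1/(2d-1)$ if $\gamma_{\sigma_j-1}\neq\gamma_{\sigma_j+1}$, and probability $0$ otherwise. The second case is impossible for a cut of $[0,n]$. Now apply \eqref{eq-weight} to $\gamma$ and to each of its $J+1$ parts.
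\end{proof}

Let $M:=84$ and $d\geq 2M$. Split the coordinates into $M$ groups, each of size at least $d/(2M)$. Let $\Pi:\Z^d\to\Z^M$ sum the coordinates within each group. With $\T=\mathbb R/2\pi\Z$ define
\[ \psi_n(\xi):=\E\,e^{i\xi\cdot\Pi X_n},\qquad\xi\in\T^M. \]
By proposition \ref{prop-basic}, $\psi_n$ is real and even in each coordinate. The normalized Haar measure of a set $B$ is written $|B|$.

\begin{lem}\label{lem-product}
Let $\epsilon:=2q_T+1/d$. If $n+n'\leq T$, then $|\psi_{n+n'}-\psi_n\psi_{n'}|\leq\epsilon$. Consequently
\begin{equation}\label{eq-power}
|\psi_{Lm}-\psi_m^L|\leq L\epsilon\quad\text{and}\quad|\psi_n|\leq|\psi_m|^L+L\epsilon\qquad\text{for } Lm\leq n\leq T.
\end{equation}
\end{lem}
\begin{proof}
Take $J=1$ and $\sigma_1=n$. Let $\mathcal G$ be the set of histories for which $n$ is a cut of $[0,n+n']$. By lemma \ref{lem-compare} the true law dominates the idealized law on $\mathcal G$, and
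\[ \P(\tilde X\in\mathcal G)\geq(1-q_T)/\kappa\geq1-\epsilon/2. \]
Both laws have mass one, so they differ by at most $\epsilon/2$ on every set. This gives the first claim. Iterating it and using $|\psi|\leq1$ gives \eqref{eq-power}.
\end{proof}

Put $w_n:=(1-\psi_n^2)^{1/2}$. If $Z$ is the difference of two independent copies of $\Pi X_n$, then $w_n(\xi)=\sqrt2\,\|\sin(\xi\cdot Z/2)\|_{L^2}$. Hence
\begin{equation}\label{eq-subadd}
w_n(\xi+\xi')\leq w_n(\xi)+w_n(\xi').
\end{equation}
With $e_i$ the $i$th unit vector, define the compact sets
\[ A_n:=\{\xi\in\T^M:w_n(\xi)\leq1/2\},\qquad B_n^i:=\{t\in\T:te_i\in A_n\}. \]
We use Kneser's inequality \cite{kn}, which states that $|B+B'|\geq\min\{1,|B|+|B'|\}$ for non-empty compact sets $B,B'\subset\T$.

\begin{lem}\label{lem-sumset}
Let $r\geq2$ be an integer, $L=2r^2$ and $n_0=4M$. Suppose that $\epsilon$ is sufficiently small, depending only on $r$. Then
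\[ |B^i_{L^jn_0}|\leq r^{-j}\qquad\text{whenever } L^jn_0\leq T. \]
For $r=2$, moreover, $|A_{8^{j+1}n_0}|\leq2^{-jM}$ whenever $8^{j+1}n_0\leq T$.
\end{lem}
\begin{proof}
We have $0\leq\psi_1(\frac\pi2e_i)\leq1-1/(2M)$. By \eqref{eq-power},
\[ |\psi_{n_0}(\tfrac\pi2e_i)|\leq e^{-2}+n_0\epsilon<\sqrt3/2. \]
So $B^i_{n_0}$ is a proper closed subset of $\T$, and $|B^i_{n_0}|<1$.

Let $Ln\leq T$ and $\xi\in A_{Ln}$. Then $|\psi_n(\xi)|^L\geq\sqrt3/2-L\epsilon\geq0.85$, and therefore
\begin{equation}\label{eq-wsmall}
w_n(\xi)^2\leq1-0.85^{2/L}\leq\frac{0.33}{L}\leq\frac1{4r^2}.
\end{equation}
By \eqref{eq-subadd} the $r$-fold sumset of $B^i_{Ln}$ lies in $B^i_n$. If $|B_n^i|<1$, Kneser's inequality gives $|B^i_{Ln}|\leq|B^i_n|/r$. The first claim follows by induction.

Now let $r=2$ and $\xi\in A_{8n}$. Let $\xi'$ be $\xi$ with all signs reversed except the $i$th. By \eqref{eq-wsmall}, $w_n(\xi)=w_n(\xi')\leq1/4$. Since $\xi+\xi'=2\xi_ie_i$, it follows that $2\xi_i\in B_n^i$ for every $i$. The doubling map preserves Haar measure, so $|A_{8n}|\leq\prod_i|B_n^i|$.
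\end{proof}

\begin{proof}[Proof of theorem \ref{thm-return}]
We have $\epsilon\leq3\theta$. Choose $\theta$ so small that lemma \ref{lem-sumset} applies with $r=2$ and that $(\sqrt3/2)^{100}+100\epsilon\leq2^{-14}$. Let $J:=\lceil\log_2H\rceil$, and choose $m=8^{j+1}n_0$ in $(\sqrt H/8,\sqrt H\,]$. Then
\[ |A_m|\leq2^{-jM}\leq CH^{-M/6}=CH^{-14}. \]
By \eqref{eq-power}, $|\psi_{n'}(\xi)|\leq2^{-14}$ whenever $\xi\notin A_m$ and $100m\leq n'\leq T$.

Call $\{\sigma_1,\dots,\sigma_J\}\subset I$ \emph{spaced} if its elements differ by at least $100m$. For a spaced set, lemma \ref{lem-compare} and Fourier inversion give
\begin{align*}
\P(X_n=0,\text{ all $\sigma_i$ are cuts of }[0,n-1])&\leq\kappa^J\,\P(\Pi\tilde X_n=0)\\
&\leq\kappa^J\int_{\T^M}\prod_{i=1}^{J-1}|\psi_{\sigma_{i+1}-\sigma_i}(\xi)|\,\mathrm d\xi\\
&\leq\kappa^J\big(|A_m|+2^{-14(J-1)}\big)\leq C\kappa^JH^{-14}.
\end{align*}
There are at most $H^J/J!$ spaced sets. On the event in the theorem, the number of spaced sets consisting of cuts is at least
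\[ (H/2-200mJ)^J/J!\geq(H/4)^J/J!, \]
provided that $H_0$ is large. So the event has probability at most $C(4\kappa)^JH^{-14}$. As $4\kappa\leq5$ and $5^J\leq5H^3$, this is at most $H^{-10}$ for large $H_0$.
\end{proof}

\section{The Empirical Distribution}\label{sec:emp}

We now estimate how many cuts the true dynamics destroy between the scales $T$ and $2T$. Only cuts that had a reasonable chance of surviving are counted in this section.

For a finite history $\gamma$ ending at time $c$, append an independent copy of $X_{[0,W]}$ to $\gamma$. Let $\pi_W(\gamma)$ be the probability that $c$ is a cut of the whole resulting history. This number can only increase if $W$ is reduced or if an initial part of $\gamma$ is removed.

\begin{deff}
Let $W=2^{k-2}$. A time $c$ is \emph{$k$-open} if $\pi_W(X_{[c-W,c]})\geq1/8$ and the same holds for the reflected trajectory $(X_{2c-t})_t$. Define
\[ \delta_k:=\P\big(0\text{ is $k$-open and a $2^k$-cut, but not a $2^{k+1}$-cut}\big). \]
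\end{deff}

\begin{thm}\label{thm-step}
Let $d$ be sufficiently large, $k\geq d^{1/4}$ and $q_{2^k}\leq\theta$. Then $\delta_k\leq Ck^{-9}$.
\end{thm}

The hypotheses of this theorem are in force for the whole section. In particular $k$ is large and $d\leq k^4$. We set
\[ T=2^k,\quad W=T/4,\quad\ell=2^{\lfloor k/2\rfloor},\quad N=20k,\quad K=k^{10},\quad K'=10^3K. \]
The first lemma shows that cuts which may be sparse are accompanied by stretches consisting almost entirely of cuts.

\begin{deff}
A \emph{good piece of $[a,u]$} is an interval $[\tau,\tau+\ell]\subset[a,u]$ whose endpoints are cuts of $[a,u]$, and in which at most $10^{-4}\ell$ times are not cuts of $[a,u]$. A time $\sigma\in[0,W]$ is \emph{promising} if $\pi_W(X_{[0,\sigma]})\geq1/8$.
\end{deff}

\begin{lem}\label{lem-pieces}
Outside an event of probability at most $(W+1)(9/10)^N$ the following holds. For every non-empty set $U\subset[0,W-\ell]$ of promising cuts of $[0,W]$, the interval $[\min U,\max U]$ contains at least
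\[ \frac{|U|}{(N+2)(\ell+1)}-1 \]
disjoint good pieces of $[0,W]$.
\end{lem}
\begin{proof}
Fix $a\in[0,W]$. We run a sequence of trials. Let $\tau_1$ be the first promising time in $[a,W-\ell]$. Given $\tau_i$, let $\rho_i$ be the first $t\in[\tau_i+\ell,W]$ such that $[\tau_i,\tau_i+\ell]$ is not a good piece of $[0,t]$. If $\rho_i$ exists, trial $i$ fails, and $\tau_{i+1}$ is the first promising time in $(\rho_i,W-\ell]$. The process stops when one of these times does not exist. They are all stopping times.

If $\rho_i>\tau_i+\ell$, then a loop ending at $\rho_i$ meets the piece, and so contains $[\tau_i+\ell,\rho_i]$. Hence for every failed trial, $[\tau_i,\rho_i]$ contains at most $\ell+1$ cuts of $[0,W]$.

Condition on $\tau_i=\sigma$ and on $X_{[0,\sigma]}$, and append an independent copy $X'$ of $X_{[0,W]}$. Consider the event that
\begin{itemize}
\item $\sigma$ is a cut of the concatenation,
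\item $\ell$ is a cut of $[0,W]$ for $X'$,
\item at most $10^{-4}\ell$ times in $[0,\ell]$ are not cuts of $[0,W]$ for $X'$.
\end{itemize}
By Markov's inequality its probability is at least $1/8-\theta-2\cdot10^4\theta\geq1/10$. By lemma \ref{lem-compare} the true conditional law of the continuation dominates the law of $X'$ on this event. By (F1) the trial succeeds for all these continuations. So $N$ trials take place and fail with probability at most $(9/10)^N$. We exclude this for every $a$.

Suppose that $[a,a']\subset[0,W-\ell]$ contains no left endpoint of a good piece. Then all trials starting in $[a,a']$ fail, there are fewer than $N$ of them, and the intervals $[\tau_i,\rho_i]$ cover the promising times in $[a,a']$. So $[a,a']$ contains at most $N(\ell+1)$ promising cuts.

Finally split $U$, in increasing order, into groups of $(N+2)(\ell+1)$ elements and a remainder. In each full group, the span of the first $N(\ell+1)+1$ elements contains the left endpoint of a good piece. This piece lies within the span of the group.
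\end{proof}

To \emph{delete} a loop $[s,t]$ from a history $\gamma$ means to pass to the history that equals $\gamma_v$ for $v\leq s$ and $\gamma_{v+t-s}$ for $v\geq s$. The next lemma would fail if a site could send the particle straight back.

\begin{lem}\label{lem-switch}
Let $s\geq1$, and let $\mathcal A$ be a set of finite trails from the origin, of lengths greater than $s$. Let $\mathcal A^+$ be the set of trails that become an element of $\mathcal A$ when some loop starting at time $s$ is deleted. Then
\[ \P(X\text{ begins with an element of }\mathcal A^+)\leq2d\;\P(X\text{ begins with an element of }\mathcal A). \]
\end{lem}
\begin{proof}
Suppose that $X$ begins with $\gamma\in\mathcal A^+$, and let $[s,t]$ be the loop to be deleted. At $x=\gamma_s$ the trail first enters by an edge $a$ and leaves by $b$. At time $t$ it enters by $b'$ and leaves by $e$. These four edges are distinct. Transpose $b$ and $e$ in the mirror $\omega_x$. The pairs $\{a,b\},\{b',e\}$ become $\{a,e\},\{b',b\}$, and no other pair changes. As $\gamma$ is a trail, its other passages through $x$ are unaffected. So in the new medium the trajectory begins with an element of $\mathcal A$.

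Let $F$ denote the event on the right of the claim. We have shown that the event on the left is covered by the images of the events
\[ F\cap\{X_s=x,\ \{X_s,X_{s+1}\}=e\} \]
under the transposition of $e$ and $b$ at $x$, as $x$, $e$ and $b$ vary. Each transposition preserves $\P$. The displayed events partition $F$, and for each of them there are fewer than $2d$ choices of $b$.
\end{proof}

Let $r_j:=K\,[20(K'+2)]^j$, and let $J$ now be the largest integer with $r_J\leq\ell/20$. Then $J\geq k/(C\log k)$.

\begin{deff}\label{def-hinge}
A time $c$ is a \emph{hinge} of a history defined on an interval containing $[c-\ell/3,c]$ if for every $0\leq j\leq J$,
\begin{itemize}
\item[(H1)] at most $r_j/10$ times in $[c-r_j,c]$ lie in loops contained in $[c-\ell/3,c]$,
\item[(H2)] there is a loop $[a,b]$ with $c-\ell/4\leq a\leq c-r_j$ and $c\leq b\leq c+(K'+1)r_j$.
\end{itemize}
\end{deff}

A hinge of an initial part of $X$ is a hinge of $X$.

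\begin{lem}\label{lem-hinge}
For every $c$ we have $\P(c\text{ is a hinge of }X)\leq2^{1-J}$.
\end{lem}
\begin{proof}
Let $S$ be the set of hinges in $[0,r_J]$, and let $S_j:=\bigcup_{c\in S}[c-r_j,c]$. We claim that $|S_j|\leq|S_{j+1}|/2$ for $j<J$.

By lemma \ref{lem-cover} there is a set $S'\subset S$ such that the intervals $[c-r_{j+1},c]$, $c\in S'$, cover $S_{j+1}$ with overlap at most two. Hence $|S'|\,r_{j+1}\leq2|S_{j+1}|$. Let $c\in S'$ and $x\in S_j\cap[c-r_{j+1},c]$, say $x\in[c'-r_j,c']$ with $c'\in S$.

Suppose first that $c'+(K'+1)r_j\leq c$. The loop given by (H2) at $c'$ contains $x$ and ends by time $c$. It starts no earlier than
\[ c'-\ell/4\geq c-\ell/20-\ell/4\geq c-\ell/3. \]
By (H1) at $c$ there are at most $r_{j+1}/10$ such $x$. In the other case $x>c-(K'+2)r_j$, and there are at most $r_{j+1}/20$ such $x$. So $|S_j|\leq\frac3{20}|S'|\,r_{j+1}$, which proves the claim.

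Therefore $|S|\leq|S_0|\leq2^{-J}(2r_J+1)$. By stationarity $\E|S|=(r_J+1)\,\P(0\text{ is a hinge})$, and the lemma follows.
\end{proof}

Fix $u\leq3T$. For $0\leq c\leq u$ define the \emph{destruction time}
\[ D(c):=\inf\big\{t>u:X_t\in\{X_0,\dots,X_c\}\big\}. \]
It is non-increasing in $c$. A cut $c$ of $[0,u]$ remains a cut of $[0,D(c)-1]$. A good piece $[\tau,\tau+\ell]$ of $[0,u]$ is called \emph{fast} if
\[ D(\tau)\leq3T\quad\text{and}\quad D(\tau)-D(\tau+\ell)\leq K\ell. \]

\begin{prop}\label{prop-fast}
The largest number of disjoint fast good pieces of $[0,u]$ has expectation at most $Ck^{-10}T/\ell$.
\end{prop}
\begin{proof}
\emph{Step 1: contacts.} Let $f(t)$ be the first non-negative time at which the site $X_t$ is visited. Put $t_0=u$ and $s_0=u+1$. Let $t_{i+1}$ be the first $t>t_i$ with $f(t)<s_i$, and let $s_{i+1}:=f(t_{i+1})$. Then $[s_i,t_i]$ is a loop for $i\geq1$, and
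\begin{equation}\label{eq-D}
D(c)=t_{i+1}\qquad\text{for } s_{i+1}\leq c<s_i.
\end{equation}

Let $H_1:=\lfloor\ell/20\rfloor$. Let $\mathcal R$ be the event that there are a loop $[s,t]\subset[0,3T]$ and an interval of $H_1$ times in $(s,t)$, at least half of which are cuts of $[s,t-1]$. By theorem \ref{thm-return} and stationarity,
\[ \P(\mathcal R)\leq(3T+1)^3H_1^{-10}\leq CT^{-2}. \]
In steps 1 to 4 we work outside $\mathcal R$ and consider a fast good piece $I=[\tau,\tau+\ell]$.

If $s_i>\tau$, then $t_{i+1}\leq3T$, and $(s_{i+1},s_i)\cap I$ contains fewer than $H_1$ times. Indeed all but $10^{-4}\ell$ of these times are cuts of $[0,u]$, and hence of $[s_{i+1},t_{i+1}-1]$. Consequently
\begin{equation}\label{eq-hop}
c-\ell/10\leq s_{i+1}\leq c<s_i\leq c+\ell/10
\end{equation}
for every $c\in[\tau+\ell/10,\tau+9\ell/10]$, where $i$ is as in \eqref{eq-D}. In particular $i\geq1$ for these $c$.

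\emph{Step 2: typical times.} Call $c\in[\tau+\ell/3,\tau+2\ell/3]$ \emph{typical} if for all integers $1\leq r\leq\ell/3$,
\begin{itemize}
\item[(a)] at most $r/10$ times in $[c-r,c+r]$ are not cuts of $[0,u]$,
\item[(b)] $D(c-r)-D(c+r)\leq K'r$.
\end{itemize}
Apply lemma \ref{lem-cover} to the counting measure on the non-cuts in $I$, and to the measure with mass $D(v-1)-D(v)$ at each $v\in(\tau,\tau+\ell]$. Each of (a) and (b) fails for at most $0.006\,\ell$ times. So $I$ has at least $\ell/4$ typical times.

Let $c$ be typical and let $i$ be as in \eqref{eq-D}. Put
\[ H:=s_i-s_{i+1}\leq\ell/5,\qquad g:=t_{i+1}-t_i=D(c)-D(s_i). \]
By (b) with $r=s_i-c$ we have $g\leq K'H$. Since $\tau$ is a cut of $[0,D(\tau)-1]$, the history $X_{[0,D(\tau)]}$ is a trail by (F2). Let $Y$ be the trail obtained from it by deleting the loop $[s_i,t_i]$. It agrees with $X$ up to time $s_i>c$.

\emph{Step 3: the case $H>K$.} The interval $[s_{i+1},s_i+g]$ is a loop of $Y$. By (a) with $r=H$, at least half of the $H-1$ times in $(s_{i+1},s_i)$ are cuts of $[0,u]$ for $X$. They are then cuts of $[0,t_{i+1}-1]$ for $X$. Every loop of $Y$ in $[0,s_i+g-1]$ containing such a time comes from a loop of $X$ in $[0,t_{i+1}-1]$ containing it. So these times are cuts of $[s_{i+1},s_i+g-1]$ for $Y$.

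For fixed values of $s_{i+1}$, $s_i$ and $g$, lemma \ref{lem-switch} and theorem \ref{thm-return} bound the probability of this by $2d(H-1)^{-10}$. Given $c$ and $H$, there are at most $H\cdot K'H$ possible triples. So a fixed time $c$ is typical in some fast good piece, with $H>K$, with probability at most
\[ \sum_{H>K}2d\,K'H^2(H-1)^{-10}\leq CdK^{-6}. \]

\emph{Step 4: the case $H\leq K$.} We show that $c$ is a hinge of $Y$. Condition (H1) follows from (a). For (H2) let $a:=f(D(c-r_j))$. By \eqref{eq-hop} applied at $c-r_j$,
\[ c-\ell/4\leq c-r_j-\ell/10\leq a\leq c-r_j. \]
We have $t_i<D(c-r_j)\leq D(\tau)$. So the time $D(c-r_j)$ of $X$ corresponds to the time
\[ b:=s_i+D(c-r_j)-t_i \]
of $Y$, and $[a,b]$ is a loop of $Y$. Since $s_i\leq c+K\leq c+r_j$, we have $t_i=D(s_i)\geq D(c+r_j)$. Now (b) gives $c<b\leq c+r_j+K'r_j$, as required.

Given $c$, there are at most $K$ possible values of $s_i$. By lemmas \ref{lem-switch} and \ref{lem-hinge}, a fixed time $c$ is typical in some fast good piece, with $H\leq K$, with probability at most $4dK2^{-J}$.

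\emph{Step 5.} There are never more than $3T/\ell$ disjoint pieces. Outside $\mathcal R$, each fast good piece contains $\ell/4$ typical times. The expectation in the proposition is therefore at most
\[ \frac{3T}\ell\,\P(\mathcal R)+\frac{4(3T+1)}\ell\big(CdK^{-6}+4dK2^{-J}\big). \]
This is at most $Ck^{-10}T/\ell$, because $d\leq k^4$, $K=k^{10}$ and $J\geq k/(C\log k)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-step}]
On the event defining $\delta_k$, a shortest loop $[s,t]$ containing $0$ has length in $(T,2T]$. So $t\geq T/2$ or $s\leq-T/2$. Let $F$ be the part of this event on which some shortest loop has $t\geq T/2$. By reversal, $\delta_k\leq2\P(F)$.

On $F$ take such a loop and any of the $T/4$ integers $c$ with $s-T/4<-c\leq s$. Then $0\leq c<2T$, and $0$ is not a cut of $[-c,3T-c]$. A loop $[s',t']$ containing $0$ with $s'\geq-c$ satisfies
\[ t'\geq s'+t-s>t-T/4\geq W. \]
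So $0$ is a cut of $[-c,W]$. By stationarity,
\begin{equation}\label{eq-U}
\frac T8\,\delta_k\leq\E|U|,
\end{equation}
where $U$ is the set of $k$-open times $c\in[0,2T)$ that are cuts of $[0,c+W]$ but not of $[0,3T]$.

Split $[0,2T)$ into $16$ intervals $[b,b+T/8)$. Fix one of them, let $U_b$ be the part of $U$ inside it, and let $u:=b+W$. The elements of $U_b$ are cuts of $[0,u]$, and they are promising for the trajectory seen from time $b$. Apply lemma \ref{lem-pieces} to that trajectory. Outside an event of probability $(W+1)(9/10)^N$, either $U_b$ is empty or $[\min U_b,\max U_b]$ contains $n_b$ disjoint good pieces of $[b,u]$, where
\[ |U_b|\leq CN\ell\,(n_b+1). \]

As $\min U_b$ is a cut of $[0,u]$, these are good pieces of $[0,u]$ by (F1). As it is not a cut of $[0,3T]$, we have $D\leq3T$ on all of them. Since $D$ is monotone and the pieces are disjoint, at most $3T/(K\ell)$ of them fail to be fast. Together with proposition \ref{prop-fast} this gives
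\[ \E|U_b|\leq CN\ell\Big(1+\frac{k^{-10}T}\ell\Big)+T(W+1)\Big(\frac9{10}\Big)^{20k}\leq Ck^{-9}T. \]
Summing over $b$ and using \eqref{eq-U} proves the theorem.
\end{proof}

\section{Passage to Infinite Times}\label{sec:conv}

Two ingredients remain. The first is a bound at the initial scale $k_0:=\lceil d^{1/4}\rceil$, which is proved in section \ref{sec:aux}.

\begin{prop}\label{prop-start}
For $d$ sufficiently large, $q_{2^{k_0}}\leq Cd^{-2}$.
\end{prop}

The second concerns the cuts that are not open. It is essential that they are charged once, and not once for each scale.

\begin{lem}\label{lem-recursion}
For $d\geq4$ and all $k_1\geq k_0$,
\[ q_{2^{k_1+1}}\leq q_{2^{k_0}}+\sum_{k=k_0}^{k_1}\delta_k+\frac13\,q_{2^{k_1}}. \]
\end{lem}
\begin{proof}
Suppose that $0$ is a $2^{k_0}$-cut but not a $2^{k_1+1}$-cut. Then for some $k\in[k_0,k_1]$ it is a $2^k$-cut but not a $2^{k+1}$-cut. So it suffices to bound by $q_{2^{k_1}}/3$ the probability that, for some $k\in[k_0,k_1]$, the time $0$ is a $2^k$-cut and is not $k$-open.

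Let $W_k:=2^{k-2}$ and $F_k:=\{\pi_{W_k}(X_{[-W_k,0]})<1/8\}$ for $k\geq k_0$, and let $F_{k_0-1}:=\emptyset$. These events increase with $k$, and $F_k\setminus F_{k-1}$ is determined by $X_{[-W_k,0]}$. By lemma \ref{lem-compare}, on $F_k$,
\begin{equation}\label{eq-cond}
\P\big(0\text{ is a cut of }[-W_k,W_k]\ \big|\ X_{[-W_k,0]}\big)\leq\frac\kappa8\leq\frac17.
\end{equation}
Suppose that $0$ is a $2^k$-cut and $F_k$ holds. Let $k'\leq k$ be the first index for which $F_{k'}$ holds. Then $0$ is a cut of $[-W_{k'},W_{k'}]$. By \eqref{eq-cond}, the probability that this happens for some $k\in[k_0,k_1]$ is at most
\[ \frac17\sum_{k'=k_0}^{k_1}\P(F_{k'}\setminus F_{k'-1})=\frac17\,\P(F_{k_1}). \]
On the other hand \eqref{eq-cond} gives $q_{2^{k_1}}\geq\frac67\P(F_{k_1})$. So this probability is at most $q_{2^{k_1}}/6$. By reversal the reflected condition contributes at most the same amount.
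\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main}]
With the constant $C$ of theorem \ref{thm-step} put
\[ Q:=\frac32\Big(q_{2^{k_0}}+C\sum_{k\geq k_0}k^{-9}\Big). \]
By proposition \ref{prop-start} and the choice of $k_0$ we have $Q=O(d^{-2})$. Take $d$ so large that $Q\leq\theta$.

Clearly $q_{2^{k_0}}\leq Q$. If $q_{2^{k_1}}\leq Q$, then theorem \ref{thm-step} applies to every $k\in[k_0,k_1]$, and lemma \ref{lem-recursion} gives
\[ q_{2^{k_1+1}}\leq\tfrac23Q+\tfrac13Q=Q. \]
Hence $q_n\leq Q$ for all $n$, and $0$ lies in no loop with probability at least $1-Q$. In that case $X$ is not periodic, so it is infinite. The existence of an infinite trajectory is a translation invariant event for the independent field $\omega$. It has positive probability, and therefore probability one.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-disp}]
We may assume $\eta<1/2$. Choose $r$ such that
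\[ \alpha:=\frac{\log r}{\log(2r^2)}>\frac12-\eta, \]
and let $L_0$ be an integer to be fixed below. By theorem \ref{thm-main}, lemma \ref{lem-product} holds for every $T$ with $\epsilon\leq C/d$. So for large $d$, lemma \ref{lem-sumset} holds for all $j$.

For large $n$ let $m$ be the largest number of the form $(2r^2)^jn_0$ not exceeding $n/L_0$. Then $|B_m^1|=O(n^{-\alpha})$ as $n\to\infty$. For $t\notin B^1_m$, \eqref{eq-power} gives
\[ |\psi_n(te_1)|\leq\lambda:=(\sqrt3/2)^{L_0}+CL_0/d. \]
Esseen's inequality \cite{ess} states that every real random variable $Z$ satisfies
\[ \P(|Z|\leq R)\leq CR\int_{-1/R}^{1/R}|\E e^{itZ}|\,\mathrm dt. \]
Apply it with $R=n^{1/2-\eta}$ and $Z=(\Pi X_n)_1$, noting that $|Z|\leq|X_n|$. This yields
\[ \P\big(|X_n|\leq n^{1/2-\eta}\big)\leq C\lambda+O(n^{1/2-\eta-\alpha}). \]
Choose first $L_0$ and then $d(\eta)$ so that $C\lambda\leq\eta$.
\end{proof}

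\section{Proof of auxiliary results}\label{sec:aux}

\subsection{Particle dynamics}

\begin{proof}[Proof of proposition \ref{prop-basic}]
Join two edges of $\Z^d$ when they are paired at a common endpoint. Every edge is joined to exactly two others, one at each of its ends. So the components are finite cycles or doubly infinite paths, and $X$ runs through one of them in a fixed direction.

Let $\gamma$ be a history on $[0,n]$ and let $0\leq u<n$. The event $X_{[-u,n-u]}=\gamma-\gamma_u$ says that $X_1=\gamma_{u+1}-\gamma_u$ and that $\omega$ is compatible with $\gamma-\gamma_u$. Its probability is the right hand side of \eqref{eq-weight}. This does not depend on $u$, and it is unchanged when $\gamma$ is reversed or moved by a symmetry of the lattice.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop-start}]
Let $T_0:=2^{k_0}$. Call a history on $[0,n]$ \emph{light} if it is a trail and visits no site more than $d/2$ times during $[0,n-1]$. Initial parts of light histories are light. If a trail has already passed $j$ times through a site, then a given unused exit has conditional probability $1/(2d-1-2j)$. So every step of a light history has conditional probability at most $1/d$.

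There are at most $r!\,d^{r/2}$ paths with $r$ steps and a given displacement. Indeed the unordered steps are determined by the axes of the cancelling pairs, of which there are at most $r/2$. Conditioning on all but the last $r$ steps, we obtain for $u\geq0$ and $n\geq1$,
\begin{equation}\label{eq-light}
\P\big(X_{[0,u+n]}\text{ is light},\ X_{u+n}=X_u\ \big|\ X_{[0,u]}\big)\leq b_n:=(r^2/d)^{r/2},
\end{equation}
where $r:=\min\{n,\lfloor d^{1/3}\rfloor\}$. We have $b_n\leq d^{-r/6}$ for all $n$, and $b_n\leq Cd^{-2}$ for $4\leq n\leq12$. As $\log T_0=O(d^{1/4})$, it follows for large $d$ that
\[ \sum_{n=1}^{T_0}b_n\leq\frac12,\qquad\sum_{n=4}^{T_0}(n+1)\,b_n\leq Cd^{-2}. \]

Suppose that $X_{[0,n]}$ is a trail but is not light, where $n\leq T_0$. Then some site, first visited before time $T_0$, is revisited $\lfloor d/2\rfloor$ times by time $T_0$ while the history is still light. Applying \eqref{eq-light} at the successive visits shows that this has probability at most $T_02^{-\lfloor d/2\rfloor}$.

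A shortest loop containing $0$ is a trail, since otherwise one period of $X$ would give a shorter one. In particular its length is at least $4$. By stationarity,
\begin{align*}
q_{T_0}&\leq\sum_{n=4}^{T_0}(n+1)\,\P\big(X_n=0,\ X_{[0,n]}\text{ is a trail}\big)\\
&\leq\sum_{n=4}^{T_0}(n+1)\big(b_n+T_02^{-\lfloor d/2\rfloor}\big)\leq Cd^{-2}.\qedhere
\end{align*}
\end{proof}

\subsection{Covering by intervals}

The following is the standard proof of the Hardy--Littlewood inequality on the line.

\begin{lem}\label{lem-cover}
Every finite family of intervals has a subfamily with the same union in which no point is covered more than twice. If $\nu$ is a finite measure on $\Z$ and $\beta>0$, then at most $6\nu(\Z)/\beta$ integers $c$ satisfy $\nu([c-r,c+r])>\beta r$ for some integer $r\geq1$.
\end{lem}
\begin{proof}
Of three intervals with a common point, one is contained in the union of the other two. So a minimal subfamily with the same union has the required property.

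For any finite set of such integers $c$, apply this to the corresponding intervals $[c-r,c+r]$. Each has at most $3r\leq3\nu([c-r,c+r])/\beta$ elements. Summing over the subfamily gives the bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bbs} C. Boldrighini, L. A. Bunimovich and Ya. G. Sinai. On the Boltzmann equation for the Lorentz gas. \emph{J. Stat. Phys.} 32 (1983), 477--501.
\bibitem{bsz} E. Bolthausen, A.-S. Sznitman and O. Zeitouni. Cut points and diffusive random walks in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003), 527--555.
\bibitem{bt} L. A. Bunimovich and S. E. Troubetzkoy. Recurrence properties of Lorentz lattice gas cellular automata. \emph{J. Stat. Phys.} 67 (1992), 289--302.
\bibitem{cl} Y. Chiffaudel and R. Lefevere. The mirrors model: macroscopic diffusion without noise or chaos. \emph{J. Phys. A} 49 (2016), 10LT02.
\bibitem{dl} M. F. Demers and C. Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.
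\bibitem{egh} D. Elboim, A. Gloria and F. Hern\'andez. Diffusivity of the Lorentz mirror model in high dimensions. Preprint, 2025.
\bibitem{es} D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023.
\bibitem{ess} C. G. Esseen. On the Kolmogorov--Rogozin inequality for the concentration function. \emph{Z. Wahrsch. Verw. Gebiete} 5 (1966), 210--216.
\bibitem{gal} G. Gallavotti. Divergences and the approach to equilibrium in the Lorentz and the wind-tree models. \emph{Phys. Rev.} 185 (1969), 308--322.
\bibitem{grim} G. Grimmett. \emph{Percolation}. Second edition, Springer, 1999.
\bibitem{gmv} G. Grimmett, M. Menshikov and S. Volkov. Random walks in random labyrinths. \emph{Markov Process. Related Fields} 2 (1996), 69--86.
\bibitem{hal} G. Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} 8 (1977), 197--211.
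\bibitem{kn} M. Kneser. Summenmengen in lokalkompakten abelschen Gruppen. \emph{Math. Z.} 66 (1956), 88--110.
\bibitem{ks} G. Kozma and V. Sidoravicius. Lower bound for the escape probability in the Lorentz mirror model on $\Z^2$. \emph{Israel J. Math.} 209 (2015), 683--685.
\bibitem{lt} C. Lutsko and B. T\'oth. Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit. \emph{Comm. Math. Phys.} 379 (2020), 589--632.
\bibitem{mst} K. Matthies, G. Stone and F. Theil. The derivation of the linear Boltzmann equation from a Rayleigh gas particle model. arXiv:1603.07574.
\bibitem{rc} Th. W. Ruijgrok and E. G. D. Cohen. Deterministic lattice gas models. \emph{Phys. Lett. A} 133 (1988), 415--418.
\bibitem{spohn} H. Spohn. The Lorentz process converges to a random flight process. \emph{Comm. Math. Phys.} 60 (1978), 277--290.
\end{thebibliography}

\end{document}
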